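\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{mainthm}{Theorem}
\renewcommand{\themainthm}{\Alph{mainthm}}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\nrm}[1]{\Vert#1\Vert}
\newcommand{\brk}[1]{\langle#1\rangle}
\newcommand{\rd}{\partial}
\newcommand{\nb}{\nabla}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\dlt}{\delta}
\newcommand{\eps}{\epsilon}
\newcommand{\lmb}{\lambda}
\newcommand{\omg}{\omega}
\newcommand{\vt}{\vartheta}
\newcommand{\bbR}{\mathbb R}
\newcommand{\bfA}{\mathbf A}
\newcommand{\bfB}{\mathbf B}
\newcommand{\bfE}{\mathbf E}
\newcommand{\bfJ}{\mathbf J}
\newcommand{\bfM}{\mathbf M}
\newcommand{\bfu}{\mathbf u}
\newcommand{\calH}{\mathcal H}
\newcommand{\calL}{\mathcal L}
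\newcommand{\calR}{\mathcal R}
\newcommand{\calX}{\mathcal X}
\newcommand{\calY}{\mathcal Y}
\newcommand{\app}{\mathrm{app}}
\newcommand{\tx}{\tilde x}

\begin{document}

\title[Blowup for resistive Hall and electron MHD with ion slip]{On finite time blowup for the resistive Hall and electron magnetohydrodynamic equations with ion slip on the whole space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Jeong and Oh proved that the Hall- and electron-magnetohydrodynamic (MHD) equations without resistivity are illposed on $\bbR^3$. Resistivity restores local wellposedness, and the question is then whether it also prevents singularities. We show that it does not when Ohm's law includes the ion slip (ambipolar diffusion) term, although this term only adds dissipation. For all positive values of the viscosity, the resistivity and the ion slip coefficient, and for every Hall coefficient, we construct smooth compactly supported data on $\bbR^3$ for which the unforced equations blow up in finite time. The magnetic field stays bounded and becomes discontinuous along a circle. The main ingredients are a self-similar reversed-field pinch, obtained by a two-parameter shooting argument, and a linear theory which bends the pinch into a ring without any knowledge of its eigenvalues.
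\end{abstract}

\maketitle

\section{Introduction}

\subsection{The systems}
We study an incompressible plasma in $\bbR^3$ with velocity $\bfu$, pressure $\mathbf p$, magnetic field $\bfB$ and current $\bfJ=\nb\times\bfB$:
\begin{equation}\tag{Hall-MHD}\label{eq:hall}
\left\{
\begin{aligned}
&\rd_t\bfu+\bfu\cdot\nb\bfu+\nb\mathbf p-\nu\Delta\bfu=\bfJ\times\bfB,\\
&\rd_t\bfB-\nb\times(\bfu\times\bfB)+\nb\times\bfE[\bfB]=0,\\
&\nb\cdot\bfu=\nb\cdot\bfB=0.
\end{aligned}\right.
\end{equation}
The electric field in the frame of the fluid is given by the generalized Ohm's law
\begin{equation}\label{eq:ohm}
\bfE[\bfB]=\eta\bfJ+h\,\bfJ\times\bfB-\kappa(\bfJ\times\bfB)\times\bfB .
\end{equation}
Its three terms are the three non-ideal effects of a partially ionized plasma: Ohmic resistivity, the Hall current, and \emph{ion slip}, which astrophysicists call ambipolar diffusion; see \cite{GR,MS}. When the fluid is held at rest one obtains the electron-MHD version
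\begin{equation}\tag{E-MHD}\label{eq:emhd}
\rd_t\bfB+\nb\times\bfE[\bfB]=0,\qquad\nb\cdot\bfB=0 .
\end{equation}

For $\eta=\kappa=0$ and $h\neq0$, Jeong and Oh \cite{JO1,JO3} found arbitrarily small $H^s$ data, $s>7/2$, which have no $H^s$ solution on any time interval. For $\eta>0$ the equations are parabolic and locally wellposed, and the basic question is whether smooth solutions stay smooth. We answer it in the negative for every $\kappa>0$, however small.

\begin{theorem}[Finite time blowup, simple version]\label{thm:simple}
Let $\nu,\eta,\kappa>0$ and $h\in\bbR$.
\begin{enumerate}
\item There is a divergence-free $\bfB_0\in C^\infty_c(\bbR^3)$ whose smooth solution to \eqref{eq:emhd} has a finite lifespan $T$, with $\nrm{\bfJ(t)}_{L^\infty}\simeq(T-t)^{-1/2}$ as $t\to T$.
\item The same is true of \eqref{eq:hall}, with data of the form $(0,\bfB_0)$.
\end{enumerate}
For any given $s<3/2$, both $\nrm{\bfB_0}_{H^s}$ and $T$ can be taken arbitrarily small.
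\end{theorem}

We record the basic structure of the equations in {\bf Section~\ref{subsec:energy}} and discuss earlier work in {\bf Section~\ref{subsec:earlier}}. The precise results are in {\bf Section~\ref{subsec:main}}, the ideas behind them in {\bf Section~\ref{subsec:ideas}}, and the notation in {\bf Section~\ref{subsec:notation}}.

\subsection{Energy identity, parabolicity and scaling}\label{subsec:energy}
By a \emph{smooth solution} on $[0,T)$ we mean one in $C([0,T);H^l)$ for every $l$. Such a solution of \eqref{eq:hall} satisfies
\[
\frac12\frac{\mathrm d}{\mathrm dt}\int|\bfu|^2+|\bfB|^2=-\int\nu|\nb\bfu|^2+\eta|\bfJ|^2+\kappa|\bfJ\times\bfB|^2 ,
\]
so ion slip increases the dissipation. Write $\bfE[\bfB]=\bfM(\bfB)\bfJ$. The matrix $\bfM(\bfB)$ is a polynomial in $\bfB$, and
\begin{equation}\label{eq:coercive}
v\cdot\bfM(\bfB)v=\eta|v|^2+\kappa|v\times\bfB|^2\ge\eta|v|^2 .
\end{equation}
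Thus the induction equation is uniformly parabolic on divergence-free fields as long as $\bfB$ is bounded. An $L^2$ estimate for differences, based on \eqref{eq:coercive}, shows that smooth solutions are unique.

Given $\ell>0$, measure $x$, $t$, $\bfB$ and $\bfu$ in units of $\ell$, $\ell^2/\eta$, $(\eta/\kappa)^{1/2}$ and $\ell/\kappa$. Then \eqref{eq:hall} becomes
\begin{equation}\label{eq:normalized}
\left\{
\begin{aligned}
&\rd_t\bfu-\nu\Delta\bfu=\mathbb P\nb\cdot(\bfB\otimes\bfB-\eps\,\bfu\otimes\bfu),\\
&\rd_t\bfB+\nb\times\bfE[\bfB]=\eps\,\nb\times(\bfu\times\bfB),
\end{aligned}\right.
\qquad\eps=\frac{\ell^2}{\eta\kappa},
\end{equation}
where $\mathbb P$ is the Leray projection. In these units $\eta=\kappa=1$ in \eqref{eq:ohm}, and the new values of $\nu$ and $h$ do not depend on $\ell$. For $\eps=0$ the second equation is \eqref{eq:emhd}.

\subsection{Earlier results}\label{subsec:earlier}

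\subsubsection{Without resistivity}
Chae and Weng \cite{CW} proved that the irresistive Hall-MHD system is not globally wellposed, using axisymmetric solutions governed by a Burgers equation. The illposedness results of \cite{JO1,JO3} come from degenerate dispersion near zeros of $\bfB$. Dai \cite{Dai} constructed blowup for the forced irresistive electron-MHD equation. Brandenburg and Zweibel \cite{BZ} observed that ion slip without resistivity creates singular current sheets at magnetic nulls; see \cite{MPN} for recent work. In \cite{CW} and \cite{BZ} the singularity is that of a scalar equation, and resistivity smooths it out.

\subsubsection{With resistivity}
Local wellposedness, and global existence for small data, are due to Chae, Degond and Liu \cite{CDL} when $\kappa=0$. For $\kappa>0$, see Mulone and Solonnikov \cite{MS} for the boundary value problem and Fan, Jia, Nakamura and Zhou \cite{FJNZ} for $\bbR^3$. Blowup criteria are given in \cite{FJNZ,GaRa}, and a class of large global solutions in \cite{Zhang}. To our knowledge, no singularity arising from smooth finite energy data without a force was known for \eqref{eq:hall} with $\nu,\eta>0$, or for \eqref{eq:emhd} with $\eta>0$, for any values of $h$ and $\kappa\ge0$.

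\subsubsection{Related problems}
Bounded solutions of uniformly parabolic quasilinear systems can become discontinuous. This was shown by Star\'a and John \cite{SJ} in dimension at least three and by Mooney \cite{Moo} in the plane. In these examples one chooses a self-similar map and then builds coefficients for it. The singularity below is of the same kind, but here the system is prescribed. The large amplitude limit of our profile equation is the model of resistive diffusion through force-free fields introduced by Low \cite{Low}, who found explosive steepening in slab geometry. Its cylindrical version was studied in \cite{RL}.

\subsection{Main results}\label{subsec:main}
The first result gives an exact singular solution which is independent of $z$. We write $y\in\bbR^2$ for the self-similar variable.

\begin{mainthm}[Self-similar reversed-field pinch]\label{thm:profile}
There is a smooth field $\bar\bfB(y)=P(|y|)e_\theta+Q(|y|)e_z$ on $\bbR^2$ with the following properties.
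\begin{enumerate}
\item $P>0$ on $(0,\infty)$, $P'(0)>0$, $Q(0)>0$, and $Q$ has exactly one zero.
\item $(P,Q)\to(P_\infty,Q_\infty)$ at infinity, with $P_\infty>0>Q_\infty$, and $|\nb^l\bar\bfB|\lesssim_l\brk y^{-l}$ for all $l\ge0$.
\item For all $\eta,\kappa>0$ and $h,T\in\bbR$, the field
\[
\bfB(t,x)=\sqrt{\frac\eta\kappa}\;\bar\bfB\Big(\frac{(x_1,x_2)}{\sqrt{\eta(T-t)}}\Big),\qquad t<T,
\]
solves \eqref{eq:emhd}, and $(0,\bfB)$ solves \eqref{eq:hall}.
\end{enumerate}
\end{mainthm}

The second result produces this singularity from compactly supported data. We identify an axisymmetric vector field with its three components in the positively oriented frame $(e_z,e_r,e_\theta)$.

\begin{mainthm}[Blowup on a circle]\label{thm:blowup}
Let $\nu,\eta,\kappa>0$ and $h\in\bbR$. There exist $\gamma\in(0,1)$, $\calR>1$ and $\ell_0\in(0,1]$ with the following property. For each $\ell\in(0,\ell_0]$ there is an axisymmetric divergence-free $\bfB_0\in C_c^\infty(\bbR^3)$, with $\nrm{\bfB_0}_{H^s}\lesssim_s\ell^{3/2-s}$ for $s\ge0$, such that \eqref{eq:hall} with data $(0,\bfB_0)$ has a smooth solution on $[0,T)$, where $T=\ell^2/\eta$. Put
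\[
\tx=(z,\,r-\calR\ell),\qquad\Gamma=\{\tx=0\},\qquad\varrho=\big(|\tx|^2+\eta(T-t)\big)^{1/2}.
\]
Then $\bfu$ and $\bfB$ are bounded on $[0,T)\times\bbR^3$, we have $|\nb\bfB|\lesssim1/\min\{\varrho,\ell\}$, and in the region $\varrho\le\ell$,
\begin{equation}\label{eq:asymptotics}
\bfB=\sqrt{\frac\eta\kappa}\;\bar\bfB\Big(\frac{\tx}{\sqrt{\eta(T-t)}}\Big)+\mathbf b,\qquad|\mathbf b|+\varrho|\nb\mathbf b|\lesssim\Big(\frac\varrho\ell\Big)^\gamma .
\end{equation}
The same statement, without $\bfu$, holds for \eqref{eq:emhd}.
\end{mainthm}

Since $P'(0)>0$, \eqref{eq:asymptotics} gives $|\bfJ|\simeq(T-t)^{-1/2}$ on the circle $\Gamma$ as $t\to T$, and Theorem~\ref{thm:simple} follows.

\begin{remark}[Nature of the singularity]
At time $T$ the poloidal field circles $\Gamma$ with a strength that tends to $(\eta/\kappa)^{1/2}P_\infty\ne0$ at $\Gamma$. So $\bfB$ loses continuity at every point of $\Gamma$. In particular, a bound on $\nrm{(\bfu,\bfB)}_{L^\infty}$ does not allow a solution to be continued. The profile $\bar\bfB$ has no zeros, so the mechanism is different from those of \cite{JO1,JO3,BZ}.
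\end{remark}

\begin{remark}[What is not proved]
The collapse is driven by ion slip and resistivity together. The Hall term may have any size, and it enters the linearized equations at top order, but it vanishes on the profile. For $\kappa=0$, cylindrically symmetric fields obey the heat equation, and global regularity in that case remains open. We also make no claim of stability: finitely many parameters of $\bfB_0$ are tuned.
\end{remark}

\subsection{Ideas of the proof}\label{subsec:ideas}

\subsubsection{The mechanism}
Ion slip transports $\bfB$ with the velocity $\kappa\bfJ\times\bfB$, which is not divergence-free. Consider a twisted flux tube inside an axial field of the opposite sign. Resistivity cancels the axial flux of the tube against the reversed flux around it. The tube contracts, and the cancellation speeds up. The tension of the azimuthal field keeps the field strength from dropping during the contraction.

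\subsubsection{Shooting}
The profile solves a fourth order system of ODEs. Solutions that are regular on the axis have two parameters, and two growing modes must be removed at infinity. We introduce two Riccati variables $X$ and $Y$, both of which tend to $1$ on the desired solution, and stop each trajectory when one of them reaches $1$ after the reversal of $Q$. Three lemmas describe the outcome on the boundary of a large rectangle of parameters. A covering argument then gives, for each large $L$, a solution with $X(L)=Y(L)=1$.

The main difficulty is the limit $L\to\infty$, since the nontrivial part of the solution could move off to infinity. In that case a rescaled limit would solve the equations without resistivity, which form an autonomous system in three variables. We exclude it by explicit barriers.

\subsubsection{From the cylinder to the whole space}
As in Rapha\"el's work on the Schr\"odinger equation \cite{Rap}, we place the lower dimensional singularity on a large ring. Curvature, truncation and the fluid velocity are then small and subcritical perturbations. Following a familiar idea (see, e.g., \cite{CRS}), we use only that the linearized flow decays up to a compact operator, and we remove the remaining modes by adjusting the data. The weighted estimates are proved by rescaling and a Liouville argument, in the spirit of \cite{Sim}.

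\subsection{Notation and conventions}\label{subsec:notation}
We write $A\lesssim B$ for $|A|\le CB$, $A\simeq B$ for two-sided bounds, and $\brk y=(1+|y|^2)^{1/2}$. The space $C^{1/2}$ is the H\"older space for the parabolic metric $|x-x'|+|t-t'|^{1/2}$. From now on we use the units of \eqref{eq:normalized}, and we put the singular time at $t=0$. In Sections~\ref{sec:prelim} and \ref{sec:profile},
\[
\xi=|y|,\qquad\mu=\tfrac12\xi^2,\qquad f'=\frac{\mathrm df}{\mathrm d\xi},\qquad\dot f=\xi f' .
\]

\subsection*{Organization of the paper}
{\bf Section~\ref{sec:prelim}} derives the profile equations and their first properties. Theorem~\ref{thm:profile} is proved in {\bf Section~\ref{sec:profile}}. {\bf Section~\ref{sec:linear}} contains the linear theory, and {\bf Section~\ref{sec:blowup}} proves Theorem~\ref{thm:blowup}.

\section{Preliminaries}\label{sec:prelim}

\subsection{The cylindrical reduction}
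With $\xi=r/\sqrt{-t}$, let
\[
\bfA_*=\sqrt{-t}\,\Big(\frac{\chi(\xi)}\xi e_\theta-a(\xi)e_z\Big),\qquad\bfB_*=\nb\times\bfA_*=Pe_\theta+Qe_z ,
\]
so that $P=a'$ and $Q=\chi'/\xi$. Put $J=P'+P/\xi$ and $V=-PJ-QQ'$. Then $\sqrt{-t}\,\bfJ_*\times\bfB_*=Ve_r$, which is a gradient, and
\[
\sqrt{-t}\,\big(\rd_t\bfA_*+\bfE[\bfB_*]\big)=hVe_r+\Big(WQ-\frac\chi\xi-Q'\Big)e_\theta+\Big(J-WP+\frac a2\Big)e_z,\qquad W=V+\frac\xi2 .
\]
If the last two components vanish, then
\begin{equation}\label{eq:potential}
\rd_t\bfA_*+\bfE[\bfB_*]=h\,\bfJ_*\times\bfB_* ,
\end{equation}
so $\bfB_*$ solves \eqref{eq:emhd} and $(0,\bfB_*)$ solves \eqref{eq:hall}. Solving for $W$, we arrive at the case $\dlt=1$ of the system
\begin{equation}\label{eq:ode}
a'=P,\quad\chi'=\xi Q,\quad J=WP-\frac a2,\quad Q'=WQ-\frac\chi\xi,\quad W=\frac{\frac12\dlt\xi+\frac12Pa+Q\chi/\xi}{\dlt+R^2},
\end{equation}
where $R^2=P^2+Q^2$. We impose
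\[
a(0)=-2j,\qquad Q(0)=q,\qquad P(0)=\chi(0)=0,
\]
so that $J(0)=j$. The parameters satisfy $q,j\ge0$, $\dlt\in[0,1]$ and $\dlt+q^2>0$. The reason for including $\dlt$ is that division by $q$ turns the solution with parameters $(q,j,1)$ into the one with parameters $(1,j/q,q^{-2})$, and leaves $W$ unchanged.

Near $\xi=0$ we write \eqref{eq:ode} as a system of integral equations for $a$, $Q$, $P/\xi$ and $\chi/\xi^2$ in the variable $\mu$. Picard iteration gives a solution which is analytic in $\mu$ and continuous in the parameters. In particular $\bfA_*$ is smooth across the axis.

For general $\dlt$ we set $V=W-\xi/2$ and
\[
Z_1=\tfrac12(\xi P-a),\qquad Z_2=\tfrac12\xi Q-\chi/\xi,\qquad G=\xi(PZ_1+QZ_2).
\]
Direct computation from \eqref{eq:ode} gives
\begin{gather}
J=Z_1+VP,\qquad Q'=Z_2+VQ,\qquad G=-\xi V(\dlt+R^2),\qquad Z_1'=\tfrac12\xi P',\qquad(\xi Z_2)'=\mu Q',\label{eq:Z}\\
RR'=-\dlt V-P^2/\xi,\qquad G'=\xi(Z_1J+Z_2Q')+\mu RR' .\label{eq:R}
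\end{gather}
All solutions are global. For $\dlt>0$ the right-hand sides in \eqref{eq:ode} grow at most linearly in the unknowns. For $\dlt=0$, \eqref{eq:R} shows that $R$ is nonincreasing and $\xi R$ is nondecreasing.

We will use two other forms of the equations. With $\rho=\exp(-\int_0^\xi W)$,
\begin{equation}\label{eq:SL}
(\rho\xi a')'+\tfrac12\rho\xi a=0,\qquad(\rho\chi'/\xi)'+\rho\chi/\xi=0 .
\end{equation}
With $(P,Q)=R(\sin\varphi,\cos\varphi)$,
\begin{equation}\label{eq:angle}
\varphi'=\frac1R\Big(\frac\chi\xi\sin\varphi-\frac a2\cos\varphi\Big)-\frac{\sin\varphi\cos\varphi}\xi .
\end{equation}

\subsection{Riccati variables and the exit radius}
Define
\[
X=\frac a{\xi P},\qquad Y=\frac{2\chi}{\xi^2Q},\qquad\Omega=\frac{2W}\xi=\frac{\dlt+P^2X+Q^2Y}{\dlt+P^2+Q^2}.
\]
Thus $\Omega$ is a weighted mean of $1$, $X$ and $Y$. Given $W$, the equations \eqref{eq:SL} are linear. So $a/j$ and $\chi/q$ extend continuously to $j=0$ and $q=0$, and we use these extensions to define $X$ and $Y$ there. We have
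\begin{gather}
\xi J/P=\mu(\Omega-X),\qquad\dot Q/Q=\mu(\Omega-Y),\label{eq:logder}\\
\dot X=1+\mu X(X-\Omega),\qquad\dot Y=2(1-Y)+\mu Y(Y-\Omega).\label{eq:riccati}
\end{gather}
When $X$ and $Y$ are compared, $\Omega$ drops out: for a constant $\beta$,
\begin{equation}\label{eq:compare}
(Y-\beta X)^{\textstyle\cdot}=2-\beta-2Y+\mu Y(Y-X)\qquad\text{wherever }Y=\beta X .
\end{equation}
For $\beta=\frac32$ the right-hand side is $\frac12-2Y+\frac13\mu Y^2$, which is positive if $\mu>6$. Hence
\begin{equation}\label{eq:barrier}
\text{for $\xi\ge4$, the inequality $Y>\tfrac32X$ persists as long as $X$ and $Y$ are finite.}
\end{equation}

Let $\vt_1,\vt_2$ be the continuous functions with $\tan\vt_1=X$, $\tan\vt_2=Y$, $\vt_1(0)=-\pi/2$ and $\vt_2(0)=\pi/4$. At a positive zero of $P$ we have $(1/X)^{\textstyle\cdot}=-\mu$, and at a zero of $Q$ we have $(1/Y)^{\textstyle\cdot}=-\mu$. So both angles cross $\pi/2+\pi\mathbb Z$ only upward, and transversally. Set
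\[
\Sigma=\{\vt_2\ge\tfrac{5\pi}4\}\cup\{\vt_1\ge\tfrac\pi4,\ \vt_2\ge\tfrac\pi2\}.
\]
The \emph{exit radius} $\xi_*\in(0,\infty]$ is the first radius at which $(\vt_1,\vt_2)\in\Sigma$. The \emph{reversal radius} $\xi_Q\le\xi_*$ is the first radius at which $\vt_2=\pi/2$, and it may also be infinite. If $q,j>0$, then
\begin{equation}\label{eq:box}
P>0,\quad Q<0,\quad X<1,\quad Y<1\qquad\text{on }(\xi_Q,\xi_*).
\end{equation}
When $\xi_*<\infty$, the exit is of \emph{type $X$} if $\vt_1(\xi_*)\ge\pi/4$, and of \emph{type $Y$} if $\vt_2(\xi_*)=5\pi/4$. Every exit has at least one type. If it has both, then $\xi_Q<\xi_*$ and $X(\xi_*)=Y(\xi_*)=1$.

\begin{lemma}\label{lem:exit}
The exit radius is a continuous function of $(q,j,\dlt)$ with values in $(0,\infty]$. It is infinite if $j=0$.
\end{lemma}

\begin{proof}
If $j=0$, then $P\equiv0$, $Q\equiv q$, $W=\xi/2$ and $\vt_2\equiv\pi/4$. Since $\Sigma$ is closed, it remains to check that for $j>0$ a trajectory which meets $\rd\Sigma$ enters the interior of $\Sigma$ at once. On $\vt_2=\pi/2$ we know that $\vt_2'>0$. If $\vt_1=\pi/4$ and $\vt_2\in[\pi/2,5\pi/4]$, then $\Omega\le1$, so $\dot X\ge1$. If $\vt_2=5\pi/4$ and $\vt_1<\pi/4$, then $P>0$ and $\Omega<1$, so $\dot Y>0$.
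\end{proof}

\subsection{A priori inequalities before the reversal}

\begin{lemma}\label{lem:before}
If $q,j>0$, then $P>0$, $Y>\max\{1,2X\}$ and $Q'<0$ on $(0,\xi_Q)$.
\end{lemma}

\begin{proof}
Near $\xi=0$ we have $Z_2=O(\xi^3)$ and $V=-\frac{j^2\xi}{2(\dlt+q^2)}+O(\xi^3)$. So for small $\xi>0$ we have $V<0$ and $Q'<0$, and hence $Y>1$. Also $J<Z_1$ and $Z_1$ is increasing there. Therefore $2P/\xi=\mu^{-1}\int_0^\xi\xi J<Z_1$, which says that $X<1-2/\mu$.

Let $(0,\xi_1)\subset(0,\xi_Q)$ be the maximal interval on which $P>0$ and $Y>\max\{1,2X\}$. We claim that $V<0$ and $X<1-2/\mu$ on the part of this interval where $\mu\le4$. Consider a first point of failure. If $V=0$ there, then \eqref{eq:Z} and \eqref{eq:R} give
\[
G'=\xi\big(Z_1^2+Z_2^2-\tfrac12P^2\big)>0,
\]
because $Z_1^2\ge2P^2/\mu$ and $Z_2\neq0$. This is impossible, since $G$ vanishes at this point and is positive before it. If instead $X=1-2/\mu$, then $X<\Omega\le1$. By \eqref{eq:riccati}, $\dot X\le4/\mu-1$ when $X\le0$, and $\dot X<1$ when $X>0$. In both cases $\dot X<4/\mu=(1-2/\mu)^{\textstyle\cdot}$, which is again impossible. This proves the claim.

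Suppose that $\xi_1<\xi_Q$. Then $X$ is bounded above near $\xi_1$, so $P>0$ and $Y=\max\{1,2X\}$ at $\xi_1$. If $Y=1$, then $\Omega<1$ and $\dot Y>0$. If $Y=2X>1$, then $\mu>4$ by the claim, and \eqref{eq:compare} gives $(Y-2X)^{\textstyle\cdot}=Y(\frac12\mu Y-2)>0$. Both contradict the definition of $\xi_1$. Finally $\Omega<Y$ on $(0,\xi_Q)$, so $Q'<0$ by \eqref{eq:logder}.
\end{proof}

\subsection{Linear parabolic systems}\label{subsec:parabolic}
We use two standard facts about systems $\rd_tw=\nb\cdot(\mathcal A\nb w+\mathcal Cw+f)$ on $[t_0,t_1]\times\bbR^d$, where $\mathcal A$ satisfies the Legendre--Hadamard condition uniformly; see \cite[Chapter 9]{Fri} and \cite{Sch}.
\begin{itemize}
\item[(P1)] If $\mathcal A$ and $\mathcal C$ are bounded with all their derivatives, there is a fundamental solution with Gaussian bounds. The Cauchy problem is solvable for bounded $f$ and bounded data. For $f=0$ it is wellposed in $H^l$ and in polynomially weighted $L^2$. Solutions of polynomial growth are unique.
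\item[(P2)] If $\mathcal A,\mathcal C,f\in C^{1/2}$, then on a unit backward cylinder $\nrm{w}_{C^{1/2}}+\nrm{\nb w}_{C^{1/2}}$ is controlled by $\nrm w_{L^\infty}+\nrm f_{C^{1/2}}$ on the doubled cylinder. If the doubled cylinder meets $t=t_0$, one intersects both with $\{t\ge t_0\}$ and adds $\nrm{w(t_0)}_{C^2}$.
\end{itemize}
By \eqref{eq:coercive}, these facts apply to systems with principal part $\rd_tw+\nb\times(\bfM\,\nb\times w)-\nb(\nb\cdot w)$. In our applications all other terms are curls. So $\nb\cdot w$ solves the heat equation, and it vanishes if it does initially.

\section{Construction of the self-similar profile}\label{sec:profile}

\subsection{Three regimes of the parameters}

\begin{lemma}[Strong current]\label{lem:strong}
Let $\dlt=1$. There is $C_0\geq1$ such that no exit of type $X$ occurs if $q=0$ or if $j\ge C_0(1+q)$.
\end{lemma}

\begin{proof}
Let $q=0$ and $j>0$. Then $Q\equiv0$ and $P'=Z_1/(1+P^2)-P/\xi$. At a first zero of $P'$ we would have $P''=P/\xi^2>0$. So $P'>0$ everywhere, $Z_1$ increases from $j$, and $X<1$.

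Now let $q>0$ and $j\ge C_0(1+q)$, and put $b=-a$ and $\bar R=\max_{[0,4]}R$. By \eqref{eq:R} and the formula for $W$, we have $R^2R'\le j+6\bar R$ on $[0,4]$. Hence $\bar R\lesssim1+q+j^{1/3}$. Given $K$, we can therefore choose $C_0$ so that $j\le b\le2j$ and $0<P\le j/K$ on $(0,4]$. Let $F=\int_0^\xi\rho\xi$. By \eqref{eq:SL}, $\rho\xi P\ge jF/2$, so $F'\ge KF/2$. For $K$ large, the weight $\rho_1=\rho b^2/\xi$ then satisfies $\int_2^3\rho_1>2\int_1^2\rho_1$. By the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:hardy}
\int_1^2\rho_1^{-1}\int_2^3\rho_1>2 .
\end{equation}

As long as $b>0$ and $\chi>0$, the quotient $v=\chi/b$ satisfies, by \eqref{eq:SL},
\[
\rho_1v'=\rho Qb+\frac{\rho P\chi}\xi,\qquad(\rho_1v')'=-\frac12\rho_1v-\frac{2\rho P\chi}{\xi^2}\le-\frac12\rho_1v .
\]
If $v'\ge0$ on $(0,3]$, this gives $v(2)\ge(\rho_1v')(2)\int_1^2\rho_1^{-1}$ and $(\rho_1v')(2)\ge\frac12v(2)\int_2^3\rho_1$, contrary to \eqref{eq:hardy}. So $\rho_1v'$ becomes negative, and it keeps decreasing as long as $b,\chi>0$.

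Suppose that there is an exit of type $X$. Then $a$ has a first zero $\xi_a\in(4,\xi_*)$. If $\chi>0$ on $(0,\xi_a)$, then $\rho_1v'$ tends to $\rho P\chi/\xi\ge0$ at $\xi_a$, which is impossible. So $\chi$ vanishes before $\xi_a$, and \eqref{eq:box} gives $Y(\xi_a)>0=X(\xi_a)$. By \eqref{eq:barrier}, $X(\xi_*)\le\frac23$, a contradiction.
\end{proof}

\begin{lemma}[Weak current]\label{lem:weak}
Let $\dlt=1$. There is $c_0\in(0,1)$ such that no exit of type $Y$ occurs if $q\ge10$ and $j\le c_0q$.
\end{lemma}

\begin{proof}
We may assume that $j>0$. We fix a large absolute constant $K$, and then take $c_0$ small. Before the reversal we have $Z_2<0$ by Lemma~\ref{lem:before}, and \eqref{eq:Z} reads
\begin{equation}\label{eq:coop}
J=\frac{(1+Q^2)Z_1+PQ|Z_2|}{1+R^2},\qquad|Q'|=\frac{(1+P^2)|Z_2|+PQZ_1}{1+R^2},\qquad(\xi|Z_2|)'=\mu|Q'| .
\end{equation}

\emph{Step 1: the interval $[0,K]$.} As $j/q\to0$, we have $Q/q\to1$, $W\to\xi/2$ and $(a,P)/j\to(a_0,a_0')$ on $[0,K]$. The convergence is uniform in $q\geq10$, by continuity in the parameters $(1,j/q,q^{-2})$. Here $a_0=\sum_l\alpha_l\xi^{2l}$, with $\alpha_0=-2$ and $(2l+2)^2\alpha_{l+1}=(l-\frac12)\alpha_l$. Since $\alpha_l>0$ for all $l\ge1$, the quotient $a_0/(\xi a_0')$ is positive for large $\xi$ and tends to $0$. Also $|Z_2(K)|\lesssim_Kj^2/q$, by \eqref{eq:coop} and Gronwall's inequality. Thus at $\xi=K$,
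\[
0<X<\tfrac1{10},\qquad|Z_2|<\xi P,\qquad P<\tfrac1{10}q,\qquad Q>\tfrac9{10}q .
\]

\emph{Step 2: growth of $P$.} Let $[K,\xi_1]$ be the maximal interval on which $P\le q/10$ and $Q\ge q/2$. On it $a>0$. While $X\le\frac1{10}$, we have $J\ge Z_1/2\ge\xi P/5$. So $\dot X=1-X\xi J/P<0$ wherever $X=\frac1{10}$. Hence $X<\frac1{10}$ and $P'\ge\xi P/8$ on the whole interval, and $\xi_1<\infty$. Next, \eqref{eq:coop} gives
\[
|Q'|\le\tfrac2{25}|Z_2|+\tfrac1{10}\xi P .
\]
Where $|Z_2|=\xi P$, this yields $(\xi|Z_2|)'\le\frac9{100}\xi^3P<(\xi^2P)'$. So $|Z_2|<\xi P$ persists, $|Q'|\le\frac85P'$, and $Q$ drops by at most $\frac4{25}q$. Since $Q$ is decreasing, we conclude that at $\xi_1$,
\[
P=\tfrac1{10}q,\qquad\tfrac12q\le Q\le q,\qquad\tfrac14q\xi_1^2\le\chi\le\tfrac12q\xi_1^2,\qquad0<a\le\tfrac1{100}q\xi_1 .
\]

\emph{Step 3: a fast half turn.} Suppose that there is an exit of type $Y$. Then $P>0$ on $(0,\xi_*]$, and $\chi$ vanishes before $\xi_*$. Consider $\xi\in[\xi_1,\xi_1+1]$, for as long as $\frac15q\xi_1^2\le\chi\le q\xi_1^2$. Since $Pa>0$, \eqref{eq:R} gives $RR'\le\xi/2+\chi/(\xi R)$, which is at most $2\xi_1$ where $R\ge q$. So $R\le q\sqrt{\xi_1}$. Then $\chi$ changes by $O(q\xi_1^{3/2})$, and the bounds on $\chi$ hold on the whole interval. In particular $\xi_1+1<\xi_*$.

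On this interval $\chi/\xi\ge q\xi_1/6$ and $a\le q\xi_1/80$. At $\xi_1$ we have $\sin\varphi\ge\frac1{11}$. By \eqref{eq:angle},
\[
\varphi'\ge\tfrac1{20}\sqrt{\xi_1}\,\sin\varphi\qquad\text{whenever }\sin\varphi\ge\tfrac1{11}\text{ or }\cos\varphi\le0 ,
\]
and hence throughout. Thus at $\xi_1+1$ we have $Q<0$ and $P\lesssim q\sqrt{\xi_1}\,e^{-\sqrt{\xi_1}/20}$. On the other hand, $P(\xi_1)=q/10$ and $|P'|\lesssim q\xi_1$ by \eqref{eq:ode}, so $a(\xi_1+1)\gtrsim q/\xi_1$. Since $\xi_1\geq K$, we get $X(\xi_1+1)>1$, contrary to \eqref{eq:box}.
\end{proof}

\begin{lemma}[Force-free limit]\label{lem:forcefree}
If $\dlt=0$, $q=1$ and $j>0$, then $\xi_*<\infty$.
\end{lemma}

\begin{proof}
By \eqref{eq:R}, $R\le1$ is nonincreasing, $\int^\infty P^2/\xi<\infty$, and $\int^\infty R=\infty$.

Suppose first that $\xi_Q=\infty$. Then $\varphi\in(0,\pi/2)$, and $\chi/R$ is increasing. It is also unbounded. Otherwise $R$ would be bounded below and $\chi=\int\xi Q$ bounded above, and the latter would give $\int^\infty R^2/\xi<\infty$. By Lemma~\ref{lem:before}, $aQ<P\chi/\xi$. So \eqref{eq:angle} gives, for large $\xi$,
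\[
\varphi'\ge\frac{\sin\varphi}\xi\Big(\frac\chi{2R}-1\Big)\ge\frac{\sin\varphi}\xi .
\]
Then $\varphi$ reaches $\pi/2$, a contradiction.

Suppose now that $\xi_Q<\xi_*=\infty$. By \eqref{eq:box}, $a/\xi$ and $-\chi/\xi^2$ are increasing on $(\xi_Q,\infty)$, and $P>a/\xi$ there. Since $\int^\infty P^2/\xi<\infty$, it follows that $a<0$, so $P$ is integrable. Then $Q$ is not integrable, so $\chi$ becomes negative, and $\chi/\xi\le-c\xi$ for large $\xi$. As $a\cos\varphi>0$, \eqref{eq:angle} gives $\varphi'\le(1/\xi-c\xi)\sin\varphi$. Then $\varphi$ returns to $\pi/2$, contrary to \eqref{eq:box}.
\end{proof}

\subsection{Solutions on finite intervals}
From now on $\dlt=1$.

\begin{proposition}\label{prop:corner}
There are a compact rectangle $D$ and a number $L_0$ such that for every $L>L_0$, some $(q,j)\in D$ with $q,j>0$ gives $\xi_Q<\xi_*=L$ and $X(L)=Y(L)=1$.
\end{proposition}

\begin{proof}
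By Lemmas~\ref{lem:exit} and \ref{lem:forcefree} and compactness, there are $M\ge10$ and $L_0$ such that $\xi_*\le L_0$ for the parameters $(1,j,M^{-2})$ with $c_0\le j\le2C_0$. Let $D=[0,M]\times[0,2C_0M]$. For $L>L_0$ it is covered by the closed sets
\[
F_X=\{\xi_*\le L,\text{ exit of type }X\},\qquad F_Y=\{\xi_*\le L,\text{ exit of type }Y\},\qquad F_L=\{\xi_*\ge L\}.
\]
The points $(0,0)$, $(M,c_0M)$ and $(M,2C_0M)$ cut $\rd D$ into three closed arcs. The arc containing the side $j=0$ misses $F_Y$, by Lemmas~\ref{lem:exit} and \ref{lem:weak}. The arc containing the side $q=0$ misses $F_X$, by Lemma~\ref{lem:strong}. The third arc misses $F_L$, by the choice of $M$.

By the lemma of Knaster, Kuratowski and Mazurkiewicz \cite{KKM}, three closed sets which cover a triangle, and each of which misses a different side, have a common point. A point of $F_X\cap F_Y\cap F_L$ has the required properties.
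\end{proof}

\subsection{Compactness}
Take $L_i\to\infty$ and solutions from Proposition~\ref{prop:corner} whose parameters converge to some $(q,j)\in D$. The solution with parameters $(q,j)$ has $\xi_*=\infty$, and we call it the \emph{limit solution}. We usually omit the index $i$ from the functions. Let $r_i$ be the largest radius below $L_i$ at which $X=\frac9{10}$.

\begin{proposition}\label{prop:compact}
The sequence $r_i$ is bounded.
\end{proposition}

We need two lemmas. The first limits the growth of $R$.

\begin{lemma}\label{lem:upper}
There are $\xi_0$ and $C$ such that for large $i$ we have $a>0$ on $[\xi_0,L_i]$,
\begin{equation}\label{eq:onesided}
R^2(\xi_2)\le R^2(\xi_1)+\frac{\xi_2^2-\xi_1^2}2+2\log\frac{\xi_1P(\xi_1)}{\xi_2P(\xi_2)}\qquad\text{for }\xi_0\le\xi_1\le\xi_2\le L_i ,
\end{equation}
and $R^2\le\mu+C$ on $[\max\{\xi_0,\xi_Q\},L_i]$.
\end{lemma}

\begin{proof}
We first show that $X$ becomes positive for the limit solution. If $j=0$, this was seen in Step~1 of Lemma~\ref{lem:weak}. Let $j>0$, and suppose that $a<0$ everywhere. Then $P$ is positive and integrable. We must have $\chi\ge0$. Otherwise $Y>0>X$ at some radius larger than $4$, the same holds for large $i$, and \eqref{eq:barrier} contradicts $X(L_i)=Y(L_i)=1$. So either $0\le Q\le q$ everywhere, or $\chi$ is bounded and $Q$ is integrable. In both cases $R$ is bounded outside a set of finite measure, and $W\ge\frac\xi{2(1+R^2)}-C$. Hence $\rho\le e^{-c\xi^2}$ for large $\xi$. But $\rho\xi P$ is increasing by \eqref{eq:SL}, so $P\to\infty$, a contradiction.

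Thus there is $\xi_0$ with $X(\xi_0)\ge c>0$ for all large $i$. Beyond $\xi_0$ we have $a>0$, so $W\ge(\log\xi P)'$ by \eqref{eq:ode}. Also $(R^2)'\le\xi-2W$ by \eqref{eq:R}. This proves \eqref{eq:onesided}. For the last claim, take $\xi_1=\xi_0$ and use $\xi_2P(\xi_2)\ge a(\xi_2)\ge a(\xi_0)\ge c\,\xi_0P(\xi_0)$.
\end{proof}

The second lemma says that the condition at $L_i$ forces $X$ and $Y$ to stay close.

\begin{lemma}\label{lem:slow}
For each $c\in(0,1)$ there is $C$ such that if $\xi_1\ge C$ and $X\ge c$ on $[\xi_1,L_i]$, then $\xi_Q<\xi_1$ and $|Y-X|\le C/\mu$ on $[\xi_1,L_i]$.
\end{lemma}

\begin{proof}
Let $A=8/c^2$ and $\beta_\pm=1\pm A/\mu$, and assume $\mu(\xi_1)\ge2A$. On $(\max\{\xi_1,\xi_Q\},L_i]$ we have $c\le X\le1$. Where $Y=\beta_\pm X$, \eqref{eq:compare} gives
\[
\pm(Y-\beta_\pm X)^{\textstyle\cdot}=\pm(2-\beta_\pm-2Y)+AXY+2AX/\mu\ge-3+\tfrac12Ac^2>0 .
\]
Since $Y=X$ at $L_i$, we get $\beta_-X<Y<\beta_+X$ on this interval. As $Y\to-\infty$ when $\xi\downarrow\xi_Q$, it follows that $\xi_Q<\xi_1$.
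\end{proof}

In particular there is an absolute constant $C_1$ such that $X\in[0.9,1]$ and $Y\in[0.85,1]$ on $[\max\{r_i,C_1\},L_i]$. Since $\dot a/a=1/X$, $\dot\chi/\chi=2/Y$, $P=a/(\xi X)$ and $Q=2\chi/(\xi^2Y)$, this gives
\begin{equation}\label{eq:sublinear}
R(\xi_2)\le2(\xi_2/\xi_1)^{2/5}R(\xi_1)\qquad\text{for }\max\{r_i,C_1\}\le\xi_1\le\xi_2\le L_i .
\end{equation}

\begin{proof}[Proof of Proposition~\ref{prop:compact}]
Suppose that $r_i\to\infty$ along a subsequence. Put $N=1+R^2$ and $m=-\xi V=\mu(1-\Omega)$. Then $G=mN$, and \eqref{eq:Z} and \eqref{eq:R} become
\begin{equation}\label{eq:energy}
\dot N=2(m-P^2),\qquad(mN)^{\textstyle\cdot}=m^2+\mu(m-P^2)+\xi^2(J^2+Q'^2).
\end{equation}

\emph{Step 1: $N\simeq\mu$ at $r_i$.} The upper bound is in Lemma~\ref{lem:upper}. Suppose that $N/\mu\to0$ at $r_i$ along a subsequence. By \eqref{eq:sublinear}, $\mu\ge4N$ on $[r_i,L_i]$ for large $i$. At $r_i$ we have $\dot X\ge0$, so $\Omega\le\frac9{10}+\frac2\mu$ and $m>N$. At a point where $m=N$,
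\[
(mN-N^2)^{\textstyle\cdot}\ge N^2+(\mu-4N)(N-P^2)>0 .
\]
So $m>N$ on $[r_i,L_i]$. This is absurd, since $m(L_i)=0$.

\emph{Step 2: the limit system.} We use the variable $s=\log(\xi/r_i)$, so that a dot denotes $\mathrm d/\mathrm ds$. We may assume that $\log(L_i/r_i)\to s_\infty\in[0,\infty]$. Consider a bounded interval of $s$ such that $X\ge c$ from its left endpoint up to $L_i$. On it $Y-X=O(1/\mu)$ by Lemma~\ref{lem:slow}. Also $a$ and $\chi$ change by bounded factors, so $R^2\simeq\mu$. Hence $\Omega-X=O(1/\mu)$. By \eqref{eq:logder} and \eqref{eq:riccati}, the functions $X$, $R^2/\mu$ and $Q^2/R^2$ are uniformly Lipschitz in $s$, and $\xi^2(J^2+Q'^2)=O(\mu)$.

Along a subsequence, these three functions therefore converge locally uniformly to limits $\omg\in(0,1]$, $n>0$ and $\sigma\in[0,1]$. The limits are defined forward up to $s_\infty$, and backward for as long as $\omg$ stays away from zero. Put $k=1-\omg$ and $g=k/\omg$. Dividing the identities \eqref{eq:energy} by $\mu$ and $\mu^2$ gives
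\[
\dot n=2k-2(2-\sigma)n,\qquad(kn)^{\textstyle\cdot}=k^2+k-(1-\sigma)n-4kn .
\]
Moreover $Q/P=\frac{2\chi}{\xi a}\cdot\frac XY$, and the logarithmic derivative of $\chi/(\xi a)$ is $2/Y-1/X-1\to g$. Thus
\begin{equation}\label{eq:ideal}
\dot\omg=1+\sigma(2k-1)-\frac{k\omg}n,\qquad\dot n=2k-2(2-\sigma)n,\qquad\dot\sigma=2\sigma(1-\sigma)g .
\end{equation}
We have $\omg(0)=\frac9{10}$ and $\omg\ge\frac9{10}$ for $s\ge0$. If $s_\infty<\infty$, then $\omg(s_\infty)=1$. If $s_\infty=\infty$, then $n\to0$ as $s\to\infty$, by \eqref{eq:sublinear}.

\emph{Step 3: a sign condition.} Let $p=k/n-1+\sigma(1-g)$. From \eqref{eq:ideal} one computes
\begin{equation}\label{eq:p}
\dot\omg=k-\omg p,\qquad\dot p=1-\sigma+\sigma g(2-g)+p\Big(\frac{3\omg-2}n+1-\sigma-3\sigma g\Big).
\end{equation}
So $\dot p>0$ wherever $p=0$ and $\frac13<\omg<1$. We claim that $p(0)<0$ and $\sigma<1$.

Suppose first that $k$ has a first zero $s_1>0$. Then $\sigma<1$, since $\sigma\equiv1$ would give $\dot k=-k(2-\omg/n)$. So $p(s_1)=\sigma(s_1)-1<0$, and hence $p(0)<0$. Otherwise $s_\infty=\infty$ and $k>0$ for all $s\geq0$. If $p\ge0$ at some $s\ge0$, then $p\to\infty$ by \eqref{eq:p}, because $n\to0$. Then $\dot\omg\to-\infty$, which is impossible. So $p<0$ for all $s\geq0$. This excludes $\sigma\equiv1$, for which $p=k(1/n-1/\omg)$. The claim follows.

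\emph{Step 4: the solution for $s<0$.} We show that $\omg$ decreases to zero at a finite $s_0<0$, while
\[
\Lambda:=(2-\sigma)n
\]
stays above $\frac38$ near $s_0$. Since $\dot\sigma\ge0$, \eqref{eq:ideal} gives
\begin{equation}\label{eq:Lambda}
\dot\Lambda\le2(2-\sigma)(k-\Lambda),\qquad\dot\omg\le1\ \text{ if }\omg\ge\tfrac12,\qquad\dot\omg\ge1-\frac{2k\omg}\Lambda\ \text{ if }\omg\le\tfrac12 .
\end{equation}
We follow the solution backward through three ranges of $\omg$.

While $\omg\ge\frac12$, Step~3 gives $p<0$ and $\dot\omg>k\ge\frac1{10}$. At $\omg=\frac23$, the inequality $p<0$ says that $\Lambda>\frac23$. From there on $\mathrm d\Lambda/\mathrm dk\ge2(\Lambda-k)$ by \eqref{eq:Lambda}. So at $\omg=\frac12$ we have $\Lambda>1-\frac16e^{1/3}>\frac34$.

While $\frac14\le\omg\le\frac12$, \eqref{eq:Lambda} shows that $\Lambda>\frac34$ persists backward, and that $\dot\omg\ge\frac13$.

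For $\omg\le\frac14$, put $d=\frac14-\omg$ and $H=\frac34-6d^2\ge\frac38$. We have
\[
H\big(\tfrac23-2d\big)-2k\omg=\tfrac18(1-4d)(1-16d^2)+4d^3>0 .
\]
So $\dot\omg>\frac13+2d$ while $\Lambda\ge H$. At a point where $\Lambda=H$ and $d>0$,
\[
(\Lambda-H)^{\textstyle\cdot}\le4(d+6d^2)-12d\,\dot\omg<0 .
\]
Hence $\Lambda>H$ persists backward, which proves the assertion. Since $\dot\omg\le2$, we have $\omg\le2(s-s_0)$. The last equation of \eqref{eq:ideal} and $\sigma<1$ then give $\sigma\to0$ as $s\downarrow s_0$.

\emph{Step 5: the contradiction.} Let $\bar\xi_i=r_ie^{s_0}$. For small $\tau>0$ and large $i$, Step~4 and Lemma~\ref{lem:upper} show that at $\xi_2=e^\tau\bar\xi_i$,
\[
P^2\ge\bar\xi_i^2/20,\qquad a\lesssim\tau\bar\xi_i^2,\qquad|\chi|\lesssim\tau\bar\xi_i^3 .
\]
Now $\int_{\xi_0}^{\xi_2}P\le a(\xi_2)$. Since $0<Q\le M$ before the reversal and $Q<0$ after it, also $\int_0^{\xi_2}\xi|Q|\le M\xi_2^2+|\chi(\xi_2)|$. As $\tau$ is arbitrary, we obtain
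\[
\int_{\bar\xi_i/2}^{\bar\xi_i}R\ud\xi=o(\bar\xi_i^2).
\]
So for fixed $\tau$ there is $\xi_1\in[e^{-\tau}\bar\xi_i,\bar\xi_i]$ with $R(\xi_1)=o(\bar\xi_i)$. The logarithm in \eqref{eq:onesided} is then negative, and \eqref{eq:onesided} gives $\frac1{20}\le o(1)+\frac12(e^{2\tau}-e^{-2\tau})$. This is false for small $\tau$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:profile}}
We show that the limit solution is the desired profile. By Proposition~\ref{prop:compact}, Lemma~\ref{lem:slow} and \eqref{eq:sublinear}, it has $\xi_Q<\infty$, and hence $j>0$. For large $\xi$ it satisfies $X\in[0.9,1]$, $Y\in[0.85,1]$ and $R\lesssim\xi^{2/5}$. Let $B=(P,Q)$, $Z=(Z_1,Z_2)$ and $\mathcal K=I-B\otimes B/(1+R^2)$. By \eqref{eq:Z},
\begin{equation}\label{eq:far}
B'=\mathcal KZ-(P/\xi,0),\qquad Z'=\tfrac12\xi\mathcal KZ-(P/2,\,Z_2/\xi),\qquad\mathcal K\ge(1+R^2)^{-1}.
\end{equation}
We use the following elementary fact. If $F\ge0$ has polynomial growth and $F'\ge c\xi^\alpha F-C\xi^\beta$ for large $\xi$, with $\alpha>0$, then $F\lesssim\xi^{\beta-\alpha}$.

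Applied to $F=|Z|$ with $(\alpha,\beta)=(\frac15,\frac25)$, it gives $|Z|\lesssim\xi^{1/5}$. So $(a/\xi)'=2Z_1/\xi^2$ and $(\chi/\xi^2)'=2Z_2/\xi^2$ are integrable, and $B$ converges to $(P_\infty,Q_\infty)=\lim(a/\xi,2\chi/\xi^2)$. Now that $R$ is bounded, the same fact gives $|Z|\lesssim\xi^{-1}$, and so $|B'|\lesssim\xi^{-1}$.

Suppose that $|Z^{(l')}|+|B^{(l'+1)}|\lesssim\xi^{-l'-1}$ for $l'<l$. Differentiating \eqref{eq:far}, we find that $Z^{(l)}$ has polynomial growth and $|Z^{(l)}|'\ge c\xi|Z^{(l)}|-C\xi^{-l}$. So the same bound holds for $l'=l$. This proves the derivative estimates.

If $q=0$, then $Z_1\ge j$ by the proof of Lemma~\ref{lem:strong}, whereas $Z\to0$. So $q>0$. Property (1) now follows from Lemma~\ref{lem:before} and \eqref{eq:box}. For large $\xi$, the functions $a/\xi$ and $-\chi/\xi^2$ are positive and increasing, so $P_\infty>0>Q_\infty$. Property (3) follows from \eqref{eq:potential} and scaling. \qed

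\section{Proof of linear statements}\label{sec:linear}

We now regard $\bfA_*$ and $\bfB_*$ as $\bbR^3$-valued functions of $t<0$ and $\tx\in\bbR^2$, and we write $\nb_0=(\rd_1,\rd_2,0)$. Let $\varrho=(|\tx|^2-t)^{1/2}$. By Theorem~\ref{thm:profile}, with \eqref{eq:potential} for the time derivatives,
\begin{equation}\label{eq:symbol}
|\rd_t^k\nb^l\bfA_*|\lesssim_{k,l}\varrho^{1-2k-l}.
\end{equation}
The linearization of $\bfE$ at a field $\bfB$ is
\[
\calL_\bfB w=\bfM(\bfB)\nb\times w+\big(D\bfM(\bfB)w\big)\nb\times\bfB .
\]

\subsection{The linearized flow in the plane}\label{subsec:flat}
Consider on $\bbR^2$ the system
\begin{equation}\label{eq:flat}
\rd_tw+\nb_0\times(\calL_{\bfB_*}w)-\nb_0(\nb_0\cdot w)=0 .
\end{equation}
Let $S(s)$ map $w(-1)$ to $v(s)=w(-e^{-s},e^{-s/2}\,\cdot)$. By (P1) and scale invariance, $S$ is a strongly continuous semigroup on $\calH=L^2(\brk y^{-4}\mathrm dy;\bbR^3)$.

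Let $\calH_0$ be the closure in $\calH$ of $\{\nb_0\times g:g\in C_c^\infty\}$. It contains every continuous divergence-free field of size $O(\brk y^\gamma)$ with $0\le\gamma<1$. Indeed, such a field has a vector potential of size $O(\brk y^{1+\gamma})$, which we may cut off and mollify. In particular $\calH_0$ is invariant under $S$.

\begin{lemma}\label{lem:dichotomy}
There are $\gamma\in(0,1)$, $c>0$ and a finite rank projection $\Pi$ on $\calH_0$, commuting with $S$, such that for $s\ge0$ and $v\in\calH_0$,
\[
\nrm{S(s)(1-\Pi)v}_\calH\lesssim e^{-(\gamma/2+c)s}\nrm v_\calH,\qquad\nrm{S(s)\Pi v}_\calH\gtrsim e^{-(\gamma/2-c)s}\nrm{\Pi v}_\calH .
\]
\end{lemma}

\begin{proof}
The function $v(s)$ solves $\rd_sv+\frac12y\cdot\nb v+\nb_0\times(\calL_{\bar\bfB}v)-\nb_0(\nb_0\cdot v)=0$. We test this equation with $\brk y^{-4}v$. The drift term gives $\frac12\nrm v_\calH^2-\nrm{\brk y^{-1}v}_\calH^2$. Using \eqref{eq:coercive}, $|\bar\bfB|\lesssim1$ and $|\nb\bar\bfB|\lesssim\brk y^{-1}$, we obtain
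\[
\frac12\frac{\mathrm d}{\mathrm ds}\nrm v_\calH^2+\frac12\nrm{\nb v}_\calH^2+\frac12\nrm v_\calH^2\le C\nrm{\brk y^{-1}v}_\calH^2 .
\]
Adding the damping term $C\brk y^{-2}v$ to the equation therefore gives a semigroup $S_0$ with $\nrm{S_0(s)}\le e^{-s/2}$. Moreover
\[
S(1)-S_0(1)=C\int_0^1S_0(1-s)\brk y^{-2}S(s)\ud s .
\]
This operator is compact, because $v\mapsto\brk y^{-2}S(\cdot)v$ is compact from $\calH$ to $L^2((0,1);\calH)$ by the energy inequality and the Aubin--Lions lemma.

So on $\calH_0$, the spectrum of $S(1)$ outside the closed disc of radius $e^{-1/2}$ consists of isolated eigenvalues of finite multiplicity. Choose $\gamma\in(0,1)$ so that the circle of radius $e^{-\gamma/2}$ avoids them, and let $\Pi$ be the Riesz projection for the exterior of this circle.
\end{proof}

We extend $\Pi$ by zero on the orthogonal complement of $\calH_0$. By density, we can fix $g_1,\dots,g_d\in C_c^\infty(\bbR^2;\bbR^3)$ such that the fields $\Pi(\nb_0\times g_k)$ form a basis of the range of $\Pi$.

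\subsection{The approximate solution}
Let $\calR$ be large, $\tx=(z,r-\calR)$, and $t\in[-1,0)$. Then $|\tx|$ is the distance to the circle $\{\tx=0\}$. For an axisymmetric field with components $F=(F_1,F_2,F_3)$ in the frame $(e_z,e_r,e_\theta)$,
\begin{equation}\label{eq:curl}
\nb\times F=\nb_0\times F+(F_3/r,0,0),\qquad\nb\cdot F=\nb_0\cdot F+F_2/r .
\end{equation}
Let $\zeta$ be a fixed smooth function of $|\tx|/\calR$, equal to $1$ for $|\tx|\le\calR/4$ and to $0$ for $|\tx|\ge\calR/2$. Define the axisymmetric fields
\[
\bfB_\app=\nb\times(\zeta\bfA_*),\qquad f_\app=\zeta\rd_t\bfA_*+\bfE[\bfB_\app]-\zeta h(\nb_0\times\bfB_*)\times\bfB_* .
\]
The last term of $f_\app$ is the gradient of a function of $t$ and $|\tx|$. Therefore
\begin{equation}\label{eq:app}
\rd_t\bfB_\app+\nb\times\bfE[\bfB_\app]=\nb\times f_\app .
\end{equation}
By \eqref{eq:potential}, \eqref{eq:symbol} and \eqref{eq:curl}, and since $\varrho\simeq\calR$ where $\zeta$ is not locally constant,
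\begin{equation}\label{eq:app-bounds}
|\rd_t^k\nb^l(\bfB_\app-\zeta\bfB_*)|\lesssim\calR^{-1}\varrho^{1-2k-l},\qquad|\rd_t^k\nb^l\bfB_\app|+\calR\,|\rd_t^k\nb^lf_\app|\lesssim\varrho^{-2k-l}.
\end{equation}

Put $\lmb=\min\{1,\varrho\}$. Let $\mathcal Q(t,x)$ be the backward parabolic cylinder of radius $\lmb(t,x)/4$ at $(t,x)$, intersected with $\{t\ge-1\}$. On the doubled cylinder $\lmb$ varies by a bounded factor. Define
\[
\nrm f_\beta=\sup_{t,x}\lmb^{-\beta}\big(\nrm f_{L^\infty(\mathcal Q)}+\lmb^{1/2}[f]_{C^{1/2}(\mathcal Q)}\big),\qquad\nrm w_\calX=\nrm w_\gamma+\nrm{\nb w}_{\gamma-1},\qquad\nrm f_\calY=\nrm f_{\gamma-1}.
\]
Let $\calX$ and $\calY$ be the corresponding spaces of axisymmetric fields. The norm $\nrm\cdot_\beta$ increases with $\beta$, and $\nrm{fg}_{\beta+\beta'}\le\nrm f_\beta\nrm g_{\beta'}$. By \eqref{eq:app-bounds},
\begin{equation}\label{eq:app-norms}
\nrm{\bfB_\app}_0+\nrm{\nb\bfB_\app}_{-1}\lesssim1,\qquad\nrm{f_\app}_\calY\lesssim\calR^{-1}.
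\end{equation}

\subsection{Solving the linearized equation}
We regard the $g_k$ as axisymmetric fields and consider
\begin{equation}\label{eq:lin}
\rd_tw+\nb\times(\calL_{\bfB_\app}w)=\nb\times f,\qquad w(-1)=\sum_{k=1}^dc_k\nb\times g_k .
\end{equation}
By Section~\ref{subsec:parabolic}, for $f\in\calY$ and $c\in\bbR^d$ there is a unique divergence-free solution on $[-1,0)$ which is bounded on compact time intervals. It is axisymmetric.

\begin{proposition}\label{prop:inverse}
For all large $\calR$ there is a linear map $f\mapsto c(f)$ such that the solution $w=\mathcal Tf$ of \eqref{eq:lin} with $c=c(f)$ satisfies
\begin{equation}\label{eq:inverse}
\nrm w_\calX+|c|\le C\nrm f_\calY ,
\end{equation}
with $C$ independent of $\calR$.
\end{proposition}

\begin{proof}
For $t_1\in[-\frac12,0)$ we impose the terminal condition
\begin{equation}\label{eq:terminal}
\Pi\big[(\zeta w)(t_1,\sqrt{-t_1}\,\cdot)\big]=0 ,
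\end{equation}
where $\zeta w$ is viewed as a function of $\tx\in\bbR^2$. We claim that for large $\calR$ it implies \eqref{eq:inverse} on $[-1,t_1]$, uniformly in $t_1$.

Applying (P2) on each cylinder after rescaling, and using the linear independence of the $\nb_0\times g_k$, we have
\begin{equation}\label{eq:schauder}
\nrm w_\calX+|c|\lesssim\sup\lmb^{-\gamma}|w|+\nrm f_\calY .
\end{equation}
So if the claim fails, there are $\calR_i\to\infty$, times $t_i$, and solutions $w_i$ on $[-1,t_i]$ satisfying \eqref{eq:terminal}, with $\sup\lmb^{-\gamma}|w_i|=1$ and $\nrm{f_i}_\calY\to0$. Choose points $(\tau_i,x_i)$ at which $\lmb^{-\gamma}|w_i|\ge\frac12$, and let $\lmb_i=\lmb(\tau_i,x_i)$. The estimate \eqref{eq:schauder} gives compactness, and we pass to subsequences freely.

\emph{Case 1: $|\tx_i|\to\infty$.} Translate $x_i$ to the origin. By \eqref{eq:app-bounds}, $\bfB_\app$ converges locally to a constant, and the initial data vanish on larger and larger balls. The limit of $w_i$ is a nonzero bounded solution of a constant coefficient parabolic system with zero data. This contradicts (P1).

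\emph{Case 2: $|\tx_i|$ is bounded.} Then $|\tx_i|\lesssim\lmb_i$ and $|\tau_i|\le\lmb_i^2$. The functions $\lmb_i^{-\gamma}w_i(\lmb_i^2t,\lmb_i\tx)$ are defined on time intervals whose endpoints tend to some $t_-<t_+$, with $t_-\ge-\infty$ and $t_+\in[-1,0]$. By \eqref{eq:curl} and \eqref{eq:app-bounds}, they converge to a divergence-free solution $w$ of \eqref{eq:flat} with $|w|\le\varrho^\gamma$. The rescaled points stay in a compact subset of $\{\varrho\ge1\}$, where the H\"older bounds are uniform. So $w\not\equiv0$.

Let $v(s)=w(-e^{-s},e^{-s/2}\,\cdot)$. Then
\[
v(s)\in\calH_0,\qquad v(s)=S(s-s')v(s')\ \text{ for }s'\le s,\qquad\nrm{v(s)}_\calH\lesssim e^{-\gamma s/2}.
\]
If $t_+<0$, then \eqref{eq:terminal} passes to the limit by dominated convergence, so $\Pi v$ vanishes at the final time. If $t_+=0$, then the bound on $v$ holds as $s\to\infty$. In both cases the second estimate of Lemma~\ref{lem:dichotomy} gives $\Pi v\equiv0$.

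If $t_-=-\infty$, the first estimate of Lemma~\ref{lem:dichotomy} gives $\nrm{v(s)}_\calH\lesssim e^{-(\gamma/2+c)(s-s')}e^{-\gamma s'/2}$, which tends to $0$ as $s'\to-\infty$. If $t_-$ is finite, the initial value of $v$ is a linear combination of the $\nb_0\times g_k$ which is annihilated by $\Pi$, so it is zero. Thus $v\equiv0$, a contradiction. The claim is proved.

Taking $f=0$ in the claim, we see that the linear map from $c\in\bbR^d$ to the left-hand side of \eqref{eq:terminal} is injective. Hence it is onto the range of $\Pi$. So for each $f$ there is a unique $c(t_1,f)$ for which \eqref{eq:terminal} holds. It is linear in $f$ and bounded uniformly in $t_1$. Let $c(f)$ be the limit of $c(-1/i,f)$ along a fixed nonprincipal ultrafilter. Then $c(f)$ is linear in $f$. On each compact time interval the solution depends continuously on $c$, so \eqref{eq:inverse} passes to the limit.
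\end{proof}

\section{Finite time blowup}\label{sec:blowup}

We now prove Theorem~\ref{thm:blowup}. We look for a solution of the form $\bfB=\bfB_\app+w$ on $[-1,0)$.

\subsection{Case of \eqref{eq:emhd}}
Let $\mathcal N(w)=\bfE[\bfB_\app+w]-\bfE[\bfB_\app]-\calL_{\bfB_\app}w$. Each term of $\mathcal N(w)$ is a polynomial in $\bfB_\app$ and $w$ multiplied by $w\,\nb w$ or by $w^2\,\nb\bfB_\app$. Since $2\gamma-1\ge\gamma-1$, \eqref{eq:app-norms} gives, on the unit ball of $\calX$,
\begin{equation}\label{eq:N}
\nrm{\mathcal N(w)-\mathcal N(w')}_\calY\lesssim(\nrm w_\calX+\nrm{w'}_\calX)\nrm{w-w'}_\calX .
\end{equation}
By Proposition~\ref{prop:inverse}, for large $\calR$ the map $w\mapsto-\mathcal T(f_\app+\mathcal N(w))$ is a contraction on a ball of radius $O(\calR^{-1})$ in $\calX$. By \eqref{eq:app}, its fixed point gives a solution of \eqref{eq:emhd} with
\begin{equation}\label{eq:data}
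\bfB(-1)=\nb\times\Big(\zeta\bfA_*(-1)+\sum_kc_kg_k\Big)\in C_c^\infty(\bbR^3),\qquad|c|\le1 .
\end{equation}

Fix $t_1<0$. On $[-1,t_1]$ we have $\bfB,\nb\bfB\in C^{1/2}$. Taking difference quotients and applying (P2) repeatedly, we see that all derivatives of $\bfB$ are bounded there. So $\bfB$ solves a linear parabolic system with the smooth coefficient $\bfM(\bfB)$, and by (P1) it lies in $C([-1,t_1];H^l)$ for every $l$. Thus $\bfB$ is a smooth solution on $[-1,0)$.

By \eqref{eq:app-bounds} and $\nrm w_\calX\le1$, we have $|\bfB|\lesssim1$ and $|\nb\bfB|\lesssim\lmb^{-1}$, and
\[
|\bfB-\bfB_*|+\varrho|\nb(\bfB-\bfB_*)|\lesssim\varrho^\gamma\qquad\text{for }\varrho\le1 .
\]
We shift time by $1$ and return to the original units. This gives \eqref{eq:asymptotics}, and \eqref{eq:data} gives the bound on $\nrm{\bfB_0}_{H^s}$. \qed

\subsection{Case of \eqref{eq:hall}}
We solve \eqref{eq:normalized} for small $\eps$, which means small $\ell$. Let
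\[
\mathcal U[F](t)=\int_{-1}^te^{\nu(t-t')\Delta}\,\mathbb P\nb\cdot F(t')\ud t' .
\]
The kernel $\mathcal O$ of $e^{\nu t\Delta}\mathbb P\nb\cdot$ obeys the classical bounds $|\rd_t^k\nb^l\mathcal O|\lesssim(|x|+\sqrt t)^{-4-2k-l}$. So $\mathcal U$ is bounded from $L^\infty$ to $C^{1/2}$ on $[-1,0)\times\bbR^3$. For $\nrm w_\calX\le1$ and small $\eps$, the equation
\begin{equation}\label{eq:u}
\bfu=\mathcal U[\bfB\otimes\bfB-\eps\,\bfu\otimes\bfu],\qquad\bfB=\bfB_\app+w,
\end{equation}
can therefore be solved by contraction. Its solution $\bfu[w]$ is axisymmetric, and uniformly in $\calR$,
\[
\nrm{\bfu[w]}_{C^{1/2}}\lesssim1,\qquad\nrm{\bfu[w]-\bfu[w']}_{C^{1/2}}\lesssim\nrm{w-w'}_\calX .
\]
Since $\nrm{\bfu\times\bfB}_\calY\lesssim\nrm\bfu_{C^{1/2}}\nrm\bfB_0$, it follows from \eqref{eq:N} that
\[
w\mapsto\mathcal T\big(\eps\,\bfu[w]\times(\bfB_\app+w)-f_\app-\mathcal N(w)\big)
\]
is a contraction on a ball of radius $O(\calR^{-1}+\eps)$ in $\calX$, provided that $\calR$ is large and $\eps$ is small. We fix such an $\calR$. For every small $\eps$, the fixed point gives a bounded solution of \eqref{eq:normalized} with $\bfu(-1)=0$ and with $\bfB(-1)$ of the form \eqref{eq:data}.

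It remains to check smoothness on $[-1,t_1]$ for $t_1<0$. Suppose that the spatial derivatives of $\bfB$ up to order $l$, and those of $\bfu$ up to order $l-1$, lie in $C^{1/2}$. This holds for $l=1$. Difference quotients in \eqref{eq:u} then give $\nb^l\bfu\in C^{1/2}$, and (P2) gives $\nb^{l+1}\bfB\in C^{1/2}$. So all derivatives are bounded, and (P1) shows as before that $\bfB\in C([-1,t_1];H^l)$ for every $l$. Finally, regard one factor of $\bfu\otimes\bfu$ in \eqref{eq:u} as a given coefficient. The resulting linear Volterra equation has a Neumann series which converges both in $L^\infty$ and in $C([-1,t_1];H^l)$. So $\bfu$ lies in the latter space, and $(\bfu,\bfB)$ is a smooth solution on $[-1,0)$.

The estimates for $\bfB$ are the same as for \eqref{eq:emhd}. Returning to the original units completes the proof. \qed

\end{document}
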